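\documentclass[leqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\Mb}{\overline M}
\newcommand{\sst}{{\rm ss}}
\newcommand{\invq}{/\!\!/}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title[GW classes and representations of conductor one]{GW classes, invariant quotients and representations of conductor one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

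\section*{Introduction}

The Gromov-Witten classes (GW-classes below) of a projective manifold lie in the cohomology of the moduli spaces $\Mb_{g,n}$ of stable curves. This cohomology contains classes of odd degree and of many Hodge types. Nevertheless, a conjecture of Levine and Pandharipande \cite{LP}, strengthened in \cite{ABPZ}, predicts that all GW-classes are tautological. Its Hodge-theoretic part is the following property of a manifold $X$:

\smallskip
\noindent $(\star)$\hfill {\it every GW-class of $X$, in every genus, is a Hodge class.}\hfill\phantom{x}
\smallskip

\noindent In particular, GW-classes of odd degree should vanish. Maulik and Ranganathan \cite{MR} point out that this vanishing is hard to explain geometrically. It does not follow from the axioms of a cohomological field theory \cite{PZ}.

Halic \cite{Ha} asked how the GW-theory of an invariant quotient $X\invq G$ is related to that of $X$, and answered the question in genus zero under transversality assumptions. Much more is now known about the numerical side of this problem; see \cite{Wo,Ir}. Here we study $(\star)$ for quotients, and for the zero loci which they contain, in all genera and with arbitrary insertions.

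The reason we find for $(\star)$ is arithmetic. Since $\Mb_{g,n}$ is smooth and proper over $\Z$, its cohomology has conductor one. GW-classes are given by algebraic correspondences. So if one of them is not a Hodge class, the Galois groups acting on the cohomology of $X$ and of $\Mb_{g,n}$ have a simple factor in common. We call $X$ {\em plain} if its cohomology has no simple factor of conductor one, and we prove the following.

\begin{itemize}
\item For {\em every} projective manifold, the GW-classes whose insertions come from plain cohomology groups are Hodge classes. Every deformation of a plain manifold satisfies $(\star)$ (theorem \ref{thm:main}).
\item Cohomology groups of Hodge level at most three are plain. So is the very general fibre $X$ of a family, as soon as the monodromy invariants of $H^*(X\times X)$ are plain (propositions \ref{prop:level} and \ref{prop:mono}).
\item Plain manifolds are stable under products, blow-ups along plain centres, surjective images and free invariant quotients (theorem \ref{thm:quot}).
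\item Property $(\star)$ holds for all smooth zero loci of ample, globally generated bundles on plain manifolds. It also holds for zero loci in quotients of vector spaces by arbitrary connected reductive groups, when the bundle comes from a representation and is generated by invariant sections. No ampleness is needed there (theorem \ref{thm:zero}).
\end{itemize}

The full conjecture is known for toric and homogeneous varieties \cite{GP}, for curves \cite{Ja}, for complete intersections in projective space \cite{ABPZ}, and for varieties with a suitable normal crossings degeneration, such as toric complete intersections with breakable Newton polytopes \cite{MR}. These proofs need a torus action or a degeneration to simple pieces. Our argument needs neither, and it applies to rigid varieties as well. Its conclusion is weaker. We do not prove that the classes are tautological, except in genus at most one, and we do not prove $(\star)$ for all manifolds. The remaining case is described at the end of the article.

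Several ideas come from earlier work. Monodromy is used to control insertions in \cite{Ja,ABPZ,MR}. Good reduction is used to study the cohomology of $\Mb_{g,n}$ in \cite{BE,BFP}. The decisive arithmetic input is a theorem of Fontaine \cite{Fo}; related results were obtained by Abrashkin.

Section \ref{sct:prep} fixes the notation and lists the results we quote. Section \ref{sct:plain} introduces plain Galois modules and proves the two criteria for recognizing them. Section \ref{sct:hodge} contains the main theorem. Sections \ref{sct:quot} and \ref{sct:zero} apply it to quotients and to zero loci.

\section{Notation and quoted results}\label{sct:prep}

For a complex projective manifold $X$, a class $\beta\in H_2(X;\Z)$ and $2g-2+n>0$, the virtual class pushes forward to an algebraic cycle on $X^n\times\Mb_{g,n}$. It defines a map
$$
\Omega^X_{g,n,\beta}:H^*(X^n;\Q)\longrightarrow H^*(\Mb_{g,n};\Q),
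$$
whose values are the GW-classes of $X$. These maps are locally constant in smooth projective families. Two manifolds are {\em deformation equivalent} if they are joined by a chain of such families over connected bases. A {\em Hodge class} is a sum of rational classes of types $(p,p)$. The {\em level} of $H^i(X)$ is the largest value of $p-q$ with $p+q=i$ and $h^{p,q}(X)\neq0$.

We put $\K=\overline\Q_7$. All ground fields $k$ are finitely generated subfields of $\C$, and $\Gamma_k=\Gal(\bar k/k)$. A {\em Galois module} is a continuous representation of some $\Gamma_k$ on a finite dimensional $\K$-vector space. For $k\subset k'$, the map $\Gamma_{k'}\to\Gamma_k$ has open image. We shall enlarge $k$ freely, so that any given finite set of varieties, morphisms and cycles is defined over it. In this way $H^i(X;\K)$ is a Galois module for every complex variety $X$.

A representation of $\Gamma_\Q$ has {\em conductor one} if it is unramified at all primes $q\neq7$ and crystalline at $7$. This property is preserved by subquotients, direct sums, duals and tensor products. We write $\chi$ for the cyclotomic character. We shall use the following results.

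\smallskip
(f1) The representations $H^j(\Mb_{g,n};\K)$ have conductor one. This holds for every smooth proper Deligne-Mumford stack over $\Z$; see \cite{BE} for $q\neq7$ and \cite{KP} for the prime $7$.

\smallskip
(f2) (Fontaine \cite{Fo}) If a representation of conductor one has all its Hodge-Tate weights in an interval of length $3$, then its semisimplification is a sum of powers of $\chi$. This is the reason for working with the prime $7$.

\smallskip
(f3) (Tate, see \cite{Co}) A continuous homomorphism $\Gamma_\Q\to PGL_m(\K)$ which is unramified almost everywhere has a continuous lift to $GL_m(\K)$ which is unramified almost everywhere.

\smallskip
(f4) (Di Matteo \cite{DM}) If $W,W'$ are non-zero representations of $\Gal(\overline\Q_7/\Q_7)$ over $\K$ and $W\otimes W'$ is crystalline, then some twist of $W$ by a character is crystalline.

\smallskip
(f5) (Faltings \cite{Fa}) For $Y$ smooth and projective over a finite extension of $\Q_7$, the representation $H^i(Y;\K)$ is Hodge-Tate, with graded pieces $H^{i-p}(Y,\Omega^p_Y)$. The comparison is compatible with products, Poincar\'e duality and cycle classes.

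\smallskip
Since $\Q_7$ has infinite transcendence degree, each of our fields $k$ embeds into a finite extension of $\Q_7$. Thus (f5) applies to every complex projective manifold.

\section{Plain Galois modules}\label{sct:plain}

We begin with a standard observation.

\begin{lemma}\label{lm:conn}
Let $U$ have conductor one. Then the Zariski closure of the image of $\Gamma_\Q$ in $GL(U)$ is connected. If $\dim U=1$, then $U$ is a power of $\chi$.
\end{lemma}

\begin{proof}
Every algebraic representation of the closure is obtained from $U$ by tensor operations and subquotients, so it has conductor one. Apply this to a faithful representation of the group of components. A crystalline representation with finite image is unramified. Hence this representation is unramified everywhere, and it is trivial by Minkowski's theorem.

A crystalline character of $\Gal(\overline\Q_7/\Q_7)$ is an unramified twist of some $\chi^a$. So if $\dim U=1$, then $U\otimes\chi^{-a}$ is unramified everywhere, hence trivial.
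\end{proof}

For a Galois module $V$, let $V^\sst$ be its semisimplification. Let $\mathcal G_V$ be the identity component of the Zariski closure of $\Gamma_k$ in $GL(V^\sst)$. It is a connected reductive group, which does not change when $k$ is enlarged.

\begin{definition}\label{def:plain}
A {\em factor} of $V$ is a surjective homomorphism $\rho:\mathcal G_V\to S$ onto a simple group of adjoint type. It induces a homomorphism from an open subgroup of $\Gamma_k$ to $S(\K)$. The factor has {\em conductor one} if this homomorphism agrees, on an open subgroup, with a composite
$$
\Gamma_k\longrightarrow\Gamma_\Q\stackrel{\rho_0}{\longrightarrow}S(\K),
$$
where $\Ad\circ\rho_0$ has conductor one.

The module $V$ is {\em plain} if it has no factor of conductor one. A complex projective variety $X$, possibly singular, is {\em plain} if $H^*(X;\K)$ is.
\end{definition}

Characters are plain, since they have no factors at all. Plainness of a variety does not depend on the choice of a model, because two models become isomorphic over a finitely generated field.

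\begin{lemma}\label{lm:perm}
Plain modules are stable under subquotients, extensions, duals and tensor products.
\end{lemma}

\begin{proof}
Let $\rho$ be a factor of $V\oplus V'$. The kernels of the projections of $\mathcal G_{V\oplus V'}$ onto $\mathcal G_V$ and $\mathcal G_{V'}$ are normal and meet trivially, so they commute. The image of each kernel in $S$ is either trivial or all of $S$, and $S$ is not commutative. So $\rho$ kills one of the kernels, and is a factor of $V$ or of $V'$. This settles direct sums. It also settles extensions, since only the semisimplification matters.

In characteristic zero, tensor products of semisimple representations are semisimple. Therefore, if $V''$ is a subquotient of a tensor construction on $V$, then $\mathcal G_{V''}$ is a quotient of $\mathcal G_V$. Every factor of $V''$ is then a factor of $V$.
\end{proof}

The first criterion concerns Hodge numbers. Fontaine's theorem cannot be applied directly, because the variety is defined over an arbitrary field and may have bad reduction. We apply it instead to a representation built from a single factor.

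\begin{proposition}\label{prop:level}
Let $Y$ be a projective manifold. If $H^i(Y)$ has level at most $3$, then it is plain.
\end{proposition}

\begin{proof}
Put $V=H^i(Y;\K)$. Suppose that $\rho:\mathcal G_V\to S$ is a factor of conductor one, with $\rho_0$ as in definition \ref{def:plain}. The image of $\rho_0$ is Zariski dense.

Write $\mathcal G_V=S_1\cdot S_2$, where $S_1$ is the almost simple normal subgroup which maps onto $S$, and $S_2$ is the identity component of $\ker\rho$. These two subgroups commute. Choose an irreducible $\mathcal G_V$-submodule $V_1\subset V^\sst$ on which $S_1$ acts non-trivially. Then $V_1=W\otimes W'$, where $W$ is an irreducible $S_1$-module of dimension at least $2$, and $S_2$ acts through $W'$. The action of $\mathcal G_V$ on $\End W\subset\End V_1$ factors through $S$. We obtain a homomorphism $S\to PGL(W)$, and by composition with $\rho_0$ a projective representation
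$$
\sigma:\Gamma_\Q\longrightarrow PGL(W).
$$
The adjoint representation of $S$ is faithful. Hence the $\Gamma_\Q$-module $\End W$ is obtained from $\Ad\circ\rho_0$ by tensor operations and subquotients, and it has conductor one.

Embed $k$ into a finite extension of $\Q_7$. On an open subgroup of the local Galois group, $\End W$ is a subquotient of $\End V^\sst$. By (f5), its Hodge-Tate weights lie in $[-3,3]$.

We now lift $\sigma$ to a representation of conductor one. By (f3) it has a lift $\tilde\sigma:\Gamma_\Q\to GL(W)$ which is unramified almost everywhere. For each prime $q$ we choose a character $\psi_q$ of the decomposition group at $q$, as follows.
\begin{itemize}
\item If $q\neq7$, then $\sigma$ is unramified at $q$. Lifting the Frobenius element to a matrix whose eigenvalues are units gives an unramified local lift. It has the form $\tilde\sigma\otimes\psi_q^{-1}$.
\item At $7$, the module $W\otimes W^\vee$ is crystalline. By (f4) there is a character $\psi_7$ such that $\tilde\sigma\otimes\psi_7^{-1}$ is crystalline.
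\end{itemize}
Almost all $\psi_q$ are unramified. The abelianization of $\Gamma_\Q$ is the product $\prod_q\Z_q^\times$ of its inertia subgroups. So there is a global character $\psi$ which agrees with $\psi_q$ on inertia for every $q$. Then $\tilde\sigma\otimes\psi^{-1}$ has conductor one.

The differences of the Hodge-Tate weights of this representation are weights of $\End W$. So its weights lie in an interval of length $3$, and by (f2) all its irreducible constituents have dimension one. But it is irreducible, since $\rho_0$ has dense image, and $\dim W\geq2$. This is a contradiction.
\end{proof}

The second criterion concerns families. Let $B$ be a geometrically integral variety over $k$, let $F=k(B)$, and let $\Delta=\Gal(\bar F/F\bar k)$ be the geometric Galois group.

\begin{proposition}\label{prop:mono}
Let $V$ be a $\Gamma_F$-module which is semisimple as a $\Delta$-module. If the Galois module $\End_\Delta V$ is plain, then $V$ is plain.
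\end{proposition}

\begin{proof}
The module $\End V$ is $\Delta$-semisimple, so taking $\Delta$-invariants is exact on its subquotients. Replacing $V$ by $V^\sst$ therefore does not change the semisimplification of $\End_\Delta V$, and we may assume that $V$ is semisimple.

Let $\mathcal G$ and $\mathcal D$ be the Zariski closures of $\Gamma_F$ and $\Delta$ in $GL(V)$. The group $\mathcal G$ is reductive and $\mathcal D$ is normal in it. Choose a $\mathcal G$-stable decomposition
$$
\Lie\mathcal G=\Lie\mathcal D\oplus\mathfrak c.
$$
For $d\in\mathcal D$ and $x\in\mathfrak c$, the element $\Ad(d)x-x$ lies in both summands, so it vanishes. Thus $\mathfrak c$ is a Galois submodule of $\End_\Delta V$, and it is plain.

Suppose that $\rho:\mathcal G_V\to S$ is a factor of conductor one. Since $\Delta$ maps trivially to $\Gamma_\Q$, the factor is trivial on an open subgroup of $\Delta$, hence on the identity component of $\mathcal D$. So $\mathfrak c$ maps onto $\Lie S$, and $\Lie S$ is a plain Galois module. This is absurd, because $\rho$ is a factor of it.
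\end{proof}

The geometric monodromy of a smooth projective family is semisimple \cite{De}. By Poincar\'e duality, the very general fibre $X$ of such a family is therefore plain whenever the monodromy invariants of $H^*(X\times X)$ are plain. This is the case, for instance, when they are spanned by algebraic classes.

\section{The Hodge type of GW-classes}\label{sct:hodge}

In order to treat arbitrary targets, we attach the notion of plainness to the insertions.

\begin{definition}
Let $X$ be a projective manifold. A class in $H^*(X;\Q)$ is {\em plain} if it is a sum of classes $c_*\delta$ of the following kind. We are given projective manifolds $Y_1,\dots,Y_m$ and plain cohomology groups $H^{i_a}(Y_a)$. The class $\delta$ lies in $\bigotimes_aH^{i_a}(Y_a;\Q)$, and $c$ is an algebraic correspondence from $\prod_aY_a$ to $X$.
\end{definition}

Plain classes are stable under correspondences and exterior products, so they form a subring. This subring contains the algebraic classes. By proposition \ref{prop:level}, it contains all the classes of degree at most $3$. If $X$ is plain, then every class on $X^n$ is plain.

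\begin{theorem}\label{thm:main}
Let $X$ be a complex projective manifold, and let $g,n,\beta$ be arbitrary.

{\rm (i)} If $\gamma\in H^*(X^n;\Q)$ is plain, then $\Omega^X_{g,n,\beta}(\gamma)$ is a Hodge class.

{\rm (ii)} If $X$ is deformation equivalent to a plain manifold, then all its GW-classes are Hodge classes.
\end{theorem}

\begin{proof}
Part (ii) follows from (i) and deformation invariance. For (i), we may assume that $\gamma=c_*\delta$, where $c$ has pure dimension and $\delta\in V:=\bigotimes_aH^{i_a}(Y_a;\Q)$. The composite $\Omega^X_{g,n,\beta}\circ c_*$ is induced by an algebraic correspondence. Let
$$
I\subset H^j(\Mb_{g,n};\Q)
$$
be the image of $V$. It is a Hodge substructure, and we may assume that it is non-zero. For $k$ large enough, $I_\K:=I\otimes\K$ is stable under $\Gamma_k$ and is a quotient of a Tate twist of $V\otimes\K$. By lemma \ref{lm:perm}, it is plain.

The Zariski closure of $\Gamma_\Q$ acting on $H^j(\Mb_{g,n};\K)$ is connected, by (f1) and lemma \ref{lm:conn}. The image of $\Gamma_k$ is open in $\Gamma_\Q$, so it has the same closure. Hence $I_\K$ is stable under the whole of $\Gamma_\Q$, and it has conductor one.

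By lemma \ref{lm:conn} again, $\mathcal G_{I_\K}$ is the full Zariski closure of $\Gamma_\Q$ acting on $I_\K^\sst$. All its algebraic representations have conductor one, so every factor of $I_\K$ has conductor one. As $I_\K$ is plain, it has no factors, and $\mathcal G_{I_\K}$ is a torus. So $I_\K^\sst$ is a sum of characters of conductor one, that is, of powers of $\chi$.

Choose a projective manifold $M$ with a generically finite surjective morphism to $\Mb_{g,n}$, defined over a number field. Pull-back embeds $I$ into $H^j(M;\Q)$. By Deligne's purity theorem, $j=2p$ is even and $I_\K^\sst$ is a sum of copies of $\chi^{-p}$. In particular $I_\K$ has a single Hodge-Tate weight.

Finally, $I$ is the image of $V$ under a correspondence between projective manifolds. We embed $k$ into a finite extension of $\Q_7$ and apply (f5) to this correspondence. It shows that the Hodge numbers of $I$ are the multiplicities of the Hodge-Tate weights of $I_\K$. Hence $I$ has type $(p,p)$.
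\end{proof}

\begin{corollary}\label{cor:van}
Let $X$ be deformation equivalent to a plain manifold. Then:

{\rm (i)} $\Omega^X_{g,n,\beta}$ vanishes on $H^{p,q}(X^n)$ whenever $p\neq q$;

{\rm (ii)} all GW-classes of $X$ of odd degree vanish;

{\rm (iii)} all GW-classes of $X$ in genus at most one are tautological.
\end{corollary}

\begin{proof}
An algebraic correspondence preserves the difference $p-q$. This gives (i) and (ii). For $g\leq1$, the even cohomology of $\Mb_{g,n}$ is tautological \cite{Ke,Pe}, which gives (iii).
\end{proof}

\section{First application: invariant quotients}\label{sct:quot}

From now on, $G$ is a connected reductive group acting on a connected manifold $X$, and $L$ is an ample $G$-linearized line bundle. We assume that

\smallskip
(a1) $X$ is either a plain projective manifold or a representation of $G$;

(a2) $G$ acts freely on the non-empty semi-stable locus $X^\sst$, and the quotient $\hat X:=X\invq G$ is projective.

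\begin{theorem}\label{thm:quot}
The following manifolds are plain, so that all their deformations satisfy $(\star)$:

{\rm (i)} products of plain manifolds, and flag bundles of vector bundles over them;

{\rm (ii)} blow-ups of plain manifolds along smooth plain centres;

{\rm (iii)} projective manifolds which are images of plain manifolds under surjective morphisms;

{\rm (iv)} the quotients $\hat X$, under the assumptions {\rm (a1)} and {\rm (a2)}.
\end{theorem}

\begin{proof}
Parts (i) and (ii) follow from lemma \ref{lm:perm}, together with the K\"unneth, projective bundle and blow-up formulas. In (iii), pull-back is injective on cohomology.

For (iv), the Kirwan map $H^*_G(X)\to H^*(\hat X)$ is surjective. For projective $X$ this is \cite[5.4]{Ki}. The same proof applies to a representation linearized by a character, using the stratification of \cite{Ho}; see also \cite[\S9]{Ki}.

In any bounded range of degrees, $H^*_G(X)$ is the cohomology of $(X\times U)/G$. Here $U$ is a free open subset of a representation of $G$, whose complement has large codimension. So the Kirwan map is a map of Galois modules. Since $G$ is connected, the Leray spectral sequence of $(X\times U)/G\to U/G$ has $E_2$-term $H^*(BG)\otimes H^*(X)$ in this range. The group $H^*(BG)$ is spanned by polynomials in Chern classes, so it is a sum of characters. We conclude by lemma \ref{lm:perm}.
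\end{proof}

Only the cohomology of $X$ enters this proof. In contrast with \cite{Ha}, no assumption is made on the spaces of stable maps to $X$ or to $\hat X$.

\subsection{Examples}

By proposition \ref{prop:level}, all manifolds of dimension at most three are plain. So is every manifold whose cohomology ring is generated by plain classes. This includes abelian varieties, and moduli spaces of stable bundles of coprime rank and degree on a curve. For the latter, the K\"unneth components of the Chern classes of a universal bundle generate the cohomology \cite{AB}.

Theorem \ref{thm:quot} can be applied repeatedly to these manifolds. For instance, start with a fake projective plane, which is rigid and has no torus action. Every free invariant quotient of a flag bundle over it satisfies $(\star)$. So does the blow-up of a projective space along it.

\section{Second application: zero loci}\label{sct:zero}

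A zero locus usually has cohomology of high level, which does not come from the ambient manifold. We control this part by proposition \ref{prop:mono}.

For a vector bundle $E$, we write $\PP(E)$ for the bundle of its one-dimensional quotients. We call $E$ ample if $\mathcal O_{\PP(E)}(1)$ is ample. On an affine variety this condition is automatic. A section is called {\em transverse} if it is transverse to the zero section.

\begin{theorem}\label{thm:zero}
Consider one of the following two situations.

{\rm (i)} $Y$ is a plain projective manifold, $\hat E$ is an ample and globally generated bundle on $Y$, and $R=H^0(Y,\hat E)$.

{\rm (ii)} $Y=\hat X$ is a quotient satisfying {\rm (a1)} and {\rm (a2)}, and $\hat E$ is the descent of an ample $G$-equivariant bundle $E$ on $X$. The space $R=H^0(X,E)^G$ generates $E$ over $X^\sst$.

Then the zero locus of a very general section in $R$ is plain. The zero locus of every transverse section in $R$ satisfies $(\star)$.
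\end{theorem}

In (ii) the bundle $\hat E$ need not be ample, so the Lefschetz theorems do not apply. The proof has two steps. The first reduces the problem to the fibres of the morphism defined by $R$. The second describes these fibres.

\begin{proposition}\label{prop:radon}
Let $P$ be a plain projective manifold, and let $\varphi:P\to\PP^r$ be a morphism all of whose fibres are plain. Then the inverse image of a very general hyperplane is plain.
\end{proposition}

\begin{proof}
We may assume that $r\geq1$. Let $B$ be the dual projective space and let $h:\mathcal H\to B$ be the universal inverse image. The variety $\mathcal H$ is a projective bundle over $P$, so it is smooth and plain. Let $V$ be the cohomology of the geometric generic fibre of $h$. It is enough to show that $V$ is plain.

In the notation of proposition \ref{prop:mono}, $V$ is $\Delta$-semisimple. Write $V=V^\Delta\oplus V'$, where $V'$ is the sum of the non-trivial simple submodules. Then
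$$
\End_\Delta V=\End(V^\Delta)\oplus\End_\Delta V'.
$$
By the theorem of the fixed part \cite{De}, $V^\Delta$ is a quotient of $H^*(\mathcal H)$. So the first summand is plain. By proposition \ref{prop:mono}, it remains to treat the second.

Consider the perverse sheaves
$$
\mathcal A=\bigoplus_i{}^p\!H^i(R\varphi_*\K)\quad\text{on }\PP^r,
\qquad
\mathcal B=\bigoplus_i{}^p\!H^i(Rh_*\K)\quad\text{on }B.
$$
They are semisimple over $\bar k$, by the decomposition theorem \cite{BBD}. Let $\mathcal A'$ and $\mathcal B'$ be the sums of their non-constant simple summands.

By proper base change, $Rh_*\K$ is the Radon transform of $R\varphi_*\K$, up to a shift. Modulo constant sheaves, the Radon transform is $t$-exact and is an equivalence between the categories of perverse sheaves on $\PP^r$ and on $B$; see \cite{Br} or \cite[Chapter IV]{KW}. It is defined over $k$. It therefore gives an isomorphism of Galois modules
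$$
\End_{\bar k}\mathcal A'\cong\End_{\bar k}\mathcal B'.
$$
Passing to the generic stalk maps the right hand side onto $\End_\Delta V'$. So it suffices to prove that $\End_{\bar k}\mathcal A$ is plain.

Choose closed points $z_1,\dots,z_m\in\PP^r$, among them a general point of the support of each simple summand of $\mathcal A$. We may take them to be $k$-rational. Since $\mathcal A$ is semisimple, the map
$$
\End_{\bar k}\mathcal A\longrightarrow\bigoplus_a\End H^*(\mathcal A_{z_a})
$$
is injective. By the decomposition theorem, $H^*(\mathcal A_{z_a})$ is the graded module associated with a Galois-stable filtration of $H^*(\varphi^{-1}(z_a))$. It is therefore plain, and lemma \ref{lm:perm} finishes the proof.
\end{proof}

\begin{lemma}\label{lm:fibres}
In situation {\rm (ii)} of theorem \ref{thm:zero}, let $\varphi:\PP(\hat E)\to\PP(R)$ be the morphism defined by $R$. The cohomology of each connected component of a fibre of $\varphi$ is generated by Chern classes of algebraic vector bundles. In particular, the fibres are plain.
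\end{lemma}

\begin{proof}
Put $W=\PP(E)$ and $L_0=\mathcal O_W(1)$, and denote the pull-back of $L$ to $W$ again by $L$. Let $W^\circ$ be the inverse image of $X^\sst$, so that $P:=\PP(\hat E)=W^\circ/G$. Since $R$ generates $E$ over $X^\sst$, we have $W^\circ\subset W^\sst(L_0)$. Let
$$
\pi:W^\sst(L_0)\longrightarrow W_0:=W\invq_{L_0}G
$$
be the quotient map. It induces a morphism $\varphi_0:P\to W_0$, which is dominant and proper, hence surjective.

Suitable powers of the sections in $R$ descend to sections of an ample line bundle on $W_0$. They have no common zero there, because $\varphi_0$ is surjective. So $\varphi$ is the composite of $\varphi_0$ with a finite morphism, and it is enough to study the fibres of $\varphi_0$.

\smallskip
{\sl Claim.} Let $s$ be an invariant section of a positive power of $L_0$, and let $W_s$ be the affine open set where $s\neq0$. Then $W^\circ\cap W_s$ is the $L$-semi-stable locus of $W_s$.
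\smallskip

One inclusion is clear. For the other, let $w\in W_s$ be $L$-semi-stable. Multiplying an invariant section on $W_s$ by a power of $s$, we see that $w$ is semi-stable on $W$ for an ample bundle $M=L_0^a\otimes L^b$, with $a,b>0$. Now $W^\circ$ is a union of non-vanishing loci of invariant sections of powers of $M$: take products of powers of elements of $R$ with invariant sections of powers of $L$ on $X$. Hence $W^\circ$ is a saturated open subset of $W^\sst(M)$. Its quotient $P$ is complete and is open in the irreducible variety $W\invq_MG$, so the two coincide. Thus $W^\sst(M)=W^\circ$, which proves the claim.

\smallskip
Fix $z\in W_0$. Let $H$ be the stabilizer of a point in the closed orbit of $\pi^{-1}(z)$; it is reductive. Let $N$ be the slice representation at this point, and let $N_0\subset N$ be its null cone. By Luna's theorem \cite{Lu},
$$
\pi^{-1}(z)\cong G\times_HN_0
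$$
with the reduced structures. Let $\theta$ be the character by which $H$ acts on the fibre of $L$ at $0\in N_0$. There is a semi-invariant section of $L|_{N_0}$ which does not vanish at $0$. Its zero set is closed and $H$-stable, and every orbit closure in $N_0$ contains $0$, so this set is empty. Thus $L|_{N_0}$ is the trivial bundle linearized by $\theta$. Invariant sections extend from closed invariant subsets of affine varieties. The claim therefore gives
$$
\varphi_0^{-1}(z)\cong\bigl(N_0\cap N^\sst(\theta)\bigr)/H,
$$
and the action of $H$ on the right is free.

This variety is the fibre over the vertex of the projective morphism
$$
Q:=N\invq_\theta H\longrightarrow N\invq H.
$$
The points of $N^\sst(\theta)$ with non-trivial stabilizer map to a closed cone in $N\invq H$. This cone misses the vertex, so it is empty, and $H$ acts freely on $N^\sst(\theta)$. Scaling contracts $N\invq H$ to its vertex. Hence
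$$
H^*(\varphi_0^{-1}(z))\cong H^*(Q)\cong H^*_H(N^\sst(\theta)).
$$
By Kirwan surjectivity, the last ring is a quotient of $H^*(BH)$. If $H$ is disconnected, one applies surjectivity to its identity component and takes invariants. Finally, $H^*(BH;\Q)$ is generated by Chern classes of representations.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:zero}]
By theorem \ref{thm:quot}, the manifolds $Y$ and $P=\PP(\hat E)$ are plain. Let $\varphi:P\to\PP(R)$ be the morphism defined by $R$. In situation (i) it is finite. In situation (ii) its fibres are plain by lemma \ref{lm:fibres}. So proposition \ref{prop:radon} applies in both cases.

Let $s\in R$ be very general. Let $Z\subset Y$ be its zero locus and let $D\subset P$ be the corresponding divisor. We have just seen that $D$ is plain. The projection $P\setminus D\to Y\setminus Z$ is a bundle of affine spaces. Hence $H^*_c(Y\setminus Z)$ equals $H^*_c(P\setminus D)$, up to a shift and a Tate twist. The long exact sequences of the pairs $(P,D)$ and $(Y,Z)$, together with lemma \ref{lm:perm}, show that $Z$ is plain.

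The transverse sections form a non-empty Zariski open subset of $R$, so their zero loci are all deformation equivalent. Theorem \ref{thm:main} gives the last assertion.
\end{proof}

\subsection{Examples}

\subsubsection{}
Let $X$ be a representation of $G$, and let $E=X\times U$ for another representation $U$. Then $R$ is the space of equivariant polynomial maps $X\to U$. The zero loci of theorem \ref{thm:zero}(ii) are geometric phases of gauged linear sigma models.

When $G$ is a torus, they are the smooth complete intersections of nef divisors in smooth projective toric varieties, with no condition on the Newton polytopes. When $G=GL_m$, they include the transverse zero loci on Grassmannians of all sums of Schur functors of the dual tautological bundle. Linear sections of Grassmannians and Fano schemes of linear subspaces on general complete intersections are of this kind. The theorem applies in the same way to zero loci in smooth projective quiver moduli spaces satisfying (a2).

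\subsubsection{}
Let $E,F$ be vector bundles on a plain manifold $Y$, with $\mathcal Hom(E,F)$ ample and globally generated. Let $T\subset E$ be the tautological subbundle on a Grassmann bundle of $E$. A general homomorphism $E\to F$ induces a section of $\mathcal Hom(T,F)$. Its zero locus is the standard resolution of a degeneracy locus.

The corresponding morphism $\varphi$ is the composite of
$$
\PP(\mathcal Hom(T,F))\longrightarrow\PP(\mathcal Hom(E,F))
$$
with a finite morphism. The non-empty fibres of the displayed map are Grassmannians. So the proof of theorem \ref{thm:zero} applies, and these resolutions satisfy $(\star)$.

\bigskip
\noindent{\sl What would a counterexample look like?\,}
Suppose that $X$ fails $(\star)$. By theorem \ref{thm:main}, every deformation of $X$ has a simple factor of conductor one in its cohomology. By the proof of proposition \ref{prop:mono}, connected geometric monodromy acts trivially on such a factor in any family. By proposition \ref{prop:level}, it occurs only in cohomology groups of level at least four.

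Such factors exist. The representation attached to the cusp form of weight $12$ provides one, and it occurs both in a Kuga-Sato variety of dimension $11$ and in $H^{11}(\Mb_{1,11})$. For manifolds carrying a factor of this kind, theorem \ref{thm:main}(i) still applies to the plain insertions. The other insertions require a property of the virtual class which goes beyond its algebraicity and its deformation invariance.

\begin{thebibliography}{ABPZ}

\bibitem[ABPZ]{ABPZ} H. Arg\"uz, P. Bousseau, R. Pandharipande, D. Zvonkine, {\it Gromov-Witten theory of complete intersections via nodal invariants}, J. Topol. 16 (2023).

\bibitem[AB]{AB} M. Atiyah, R. Bott, {\it The Yang-Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London A 308 (1983).

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, {\it Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BFP]{BFP} J. Bergstr\"om, C. Faber, S. Payne, {\it Polynomial point counts and odd cohomology vanishing on moduli spaces of stable curves}, Ann. of Math. 199 (2024).

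\bibitem[BE]{BE} T. van den Bogaart, B. Edixhoven, {\it Algebraic stacks whose number of points over finite fields is a polynomial}, in: Number fields and function fields, Progr. Math. 239, Birkh\"auser, 2005.

\bibitem[Br]{Br} J.-L. Brylinski, {\it Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques}, Ast\'erisque 140--141 (1986).

\bibitem[Co]{Co} B. Conrad, {\it Lifting global representations with local properties}, preprint, 2011, \S5.

\bibitem[De]{De} P. Deligne, {\it Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem[DM]{DM} G. Di Matteo, {\it On admissible tensor products in $p$-adic Hodge theory}, Compos. Math. 149 (2013).

\bibitem[Fa]{Fa} G. Faltings, {\it $p$-adic Hodge theory}, J. Amer. Math. Soc. 1 (1988).

\bibitem[Fo]{Fo} J.-M. Fontaine, {\it Sch\'emas propres et lisses sur $\Z$}, in: Proceedings of the Indo-French Conference on Geometry, Hindustan Book Agency, 1993.

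\bibitem[GP]{GP} T. Graber, R. Pandharipande, {\it Localization of virtual classes}, Invent. Math. 135 (1999).

\bibitem[Ha]{Ha} M. Halic, {\it GW invariants and invariant quotients}, arXiv preprint, 2000.

\bibitem[Ho]{Ho} V. Hoskins, {\it Stratifications associated to reductive group actions on affine spaces}, Q. J. Math. 65 (2014).

\bibitem[Ir]{Ir} H. Iritani, {\it Fourier analysis of equivariant quantum cohomology}, arXiv:2501.18849.

\bibitem[Ja]{Ja} F. Janda, {\it Gromov-Witten theory of target curves and the tautological ring}, Michigan Math. J. 66 (2017).

\bibitem[Ke]{Ke} S. Keel, {\it Intersection theory of moduli space of stable $n$-pointed curves of genus zero}, Trans. Amer. Math. Soc. 330 (1992).

\bibitem[KW]{KW} R. Kiehl, R. Weissauer, {\it Weil conjectures, perverse sheaves and $l$-adic Fourier transform}, Springer, 2001.

\bibitem[Ki]{Ki} F. Kirwan, {\it Cohomology of quotients in symplectic and algebraic geometry}, Princeton University Press, 1984.

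\bibitem[KP]{KP} D. Kubrak, A. Prikhodko, {\it $p$-adic Hodge theory for Artin stacks}, Mem. Amer. Math. Soc. (2024).

\bibitem[LP]{LP} M. Levine, R. Pandharipande, {\it Algebraic cobordism revisited}, Invent. Math. 176 (2009).

\bibitem[Lu]{Lu} D. Luna, {\it Slices \'etales}, M\'em. Soc. Math. France 33 (1973).

\bibitem[MR]{MR} D. Maulik, D. Ranganathan, {\it Gromov-Witten theory, degenerations, and the tautological ring}, arXiv:2510.04779.

\bibitem[PZ]{PZ} R. Pandharipande, D. Zvonkine, {\it Cohomological field theories with non-tautological classes}, Ark. Mat. 57 (2019).

\bibitem[Pe]{Pe} D. Petersen, {\it The structure of the tautological ring in genus one}, Duke Math. J. 163 (2014).

\bibitem[Wo]{Wo} C. Woodward, {\it Quantum Kirwan morphism and Gromov-Witten invariants of quotients I--III}, Transform. Groups 20 (2015).

\end{thebibliography}
\end{document}
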